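# Cusp forms and the Plancherel decomposition for algebraic homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=G/H$ be a quasi-affine homogeneous space of a real semisimple group, with an invariant measure. We define regularized unipotent integrals on all smooth vectors of $L^2(X)$ and prove that the resulting cusp forms are exactly the smooth vectors of the discrete series. Under a transversality condition we determine the rest of $L^2(X)$, with multiplicities: it is induced from the $L^2$-spaces of generic horospheres. The condition holds for all symmetric spaces and for large families of non-spherical spaces.

## Introduction

In this article we extend Harish-Chandra's description of the discrete series by cusp forms to homogeneous spaces that need not be symmetric or spherical. We also relate the unipotent integrals to the continuous spectrum.

Andersen, Flensted-Jensen and Schlichtkrull [1] asked whether the series in the Plancherel decomposition of a symmetric space, and in particular the discrete series, can be described by unipotent integrals. Van den Ban and Kuit [2] defined cusp forms in split rank one. Van den Ban, Kuit and Schlichtkrull [3] classified the convergent integrals for $\mathrm{SL}(n,\mathbb R)/\mathrm S(\mathrm{GL}(n-1,\mathbb R)\times\mathrm{GL}(1,\mathbb R))$ and showed that they characterize its discrete series.

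Two obstacles prevent such a theorem for absolutely convergent integrals in general. The integrals can diverge, as for $\mathrm{SL}(3,\mathbb H)/\mathrm{Sp}(1,2)$ [11]. Moreover, the discrete series can contain positive functions [1].

Let $Q=LU$ be a parabolic subgroup. Our first result (Theorem 3.1) is that for suitable $b$ in the center of $\mathcal U(\mathfrak l)$ the operator
$$b\int_U\pi(u)\,du$$
has a canonical meaning on the smooth vectors of every unitary representation $\pi$.

The second result (Theorem 3.2) is a Plancherel decomposition for the spaces that we call transverse. Let $Y_Q$ be the space of generic $U$-orbits in $X$. Then
$$L^2(X)\simeq L^2_{\rm ds}(X)\oplus\bigoplus_Q\operatorname{Ind}_{\bar Q}^G L^2(Y_Q)^{++}.$$
The sum is over the proper standard $Q$ for which $U$ acts generically freely. The space $L^2(Y_Q)^{++}$ is an explicit spectral subspace, which is discrete modulo the center of $L$. The isomorphism is given by wave operators.

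The third result (Theorem 3.4) is that, for every $X$, the regularized integrals cut out exactly the discrete series. For transverse $X$ the generic horospheres suffice. They also determine the filtration of $L^2(X)$ by the number of continuous parameters. This gives an answer to the question of [1] in every rank.

We do not classify the discrete series. For non-transverse $X$ we prove only that the right-hand side above embeds in $L^2(X)$, and this embedding can be proper.

For symmetric spaces the Plancherel theorem is due to Delorme [8] and van den Ban and Schlichtkrull [4]. For real spherical spaces see [9], [10] and [20]; the model for Levi varieties and Radon transforms is the $p$-adic theory of Sakellaridis and Venkatesh [23]. Krötz [18] determined the kernel of the Radon transform on integrable analytic vectors of a symmetric space. Theorem 3.2(i) has a precursor for real spherical spaces in [19]. Beyond spherical spaces, the closest results are the temperedness criterion of Benoist and Kobayashi [5] and the asymptotic description of the Plancherel support by Harris and Oshima [12]. Our proofs use none of these Plancherel theorems.

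Several methods are borrowed. Tensoring with finite-dimensional representations to regularize integrals is due to Vogan and Wallach [24]. The wave operators combine Cook's method with Harish-Chandra's construction of constant terms; compare [13]. The main new step is the estimate of invariant generalized functions in Section 5. It draws on Bernstein's volume estimates [6], Knop's geometry of $T^*X$ [16], and the blow-up of submanifolds of graded groups by Magnani and Vittone [21].

Sections 1 and 2 contain the preliminaries. The theorems are stated in Section 3 and proved in Sections 4–7.

## 1. Parabolic subgroups and unitary representations

### 1.1. Parabolic subgroups

Let $\mathbf G$ be a connected semisimple algebraic group over $\mathbb R$, and let $G=\mathbf G(\mathbb R)^0$. Bold letters denote complex varieties. We identify $\mathfrak g$ with its dual by the Killing form.

Call $E\in\mathfrak g\setminus\{0\}$ *integral* if $\operatorname{ad}E$ is diagonalizable with integer eigenvalues. The zero, positive and negative eigenvalues define $\mathfrak l,\mathfrak u,\bar{\mathfrak u}$, and parabolic subgroups $Q=LU$ and $\bar Q=L\bar U$. Fix a maximal split abelian subalgebra $\mathfrak a_0$ and a positive system. For each proper standard $Q$, fix an integral $E\in\mathfrak a_0$ defining it. Put
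$$a_t=\exp tE,\qquad \delta(l)=|\det\operatorname{Ad}(l)|_{\mathfrak u}|,\qquad r=\tfrac12\operatorname{tr}(\operatorname{ad}E|_{\mathfrak u}).$$

Choose a Cartan subalgebra $\mathfrak t\subset\mathfrak l_{\mathbb C}$ defined over $\mathbb R$, and a Borel subgroup $\mathbf B\subset\mathbf Q$ whose Lie algebra contains $\mathfrak t$. We use the usual notation $\rho,W,W_L,\Sigma(\mathfrak u)$. The words *real* and *rational* for elements of $\mathfrak t^*$ refer to the real and rational spans of the roots.

We identify the center $\mathcal Z(\mathfrak l)$ with $\mathbb C[\mathfrak t^*]^{W_L}$ so that $b$ acts on a highest weight vector of weight $\mu$ by $b(\mu+\rho)$. Thus $b$ acts by $b(\lambda)$ on $\delta^{-1/2}\tau$ if $\tau$ has infinitesimal character $\lambda$. The element
$$D=E+r$$
corresponds to $\lambda\mapsto\lambda(E)$.

An element of $\mathcal Z(\mathfrak g)=\mathbb C[\mathfrak t^*]^W$ is congruent modulo $\mathcal U(\mathfrak g)\mathfrak u$ to the same polynomial in $\mathcal Z(\mathfrak l)$. Hence
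$$P(x)=\prod_{w\in W_L\backslash W}\big(x-(w\lambda)(E)\big)\in\mathcal Z(\mathfrak g)[x]$$
satisfies
$$P(D)\in\mathcal U(\mathfrak g)\mathfrak u,\qquad P(E-r)\in\mathfrak u\,\mathcal U(\mathfrak g).\tag{1.1}$$
The second relation is the transpose of the first.

Let $\mathcal B_Q$ be the set of finite products of $D$ and the polynomials
$$d_c(\lambda)=\prod_{\alpha\in\Sigma(\mathfrak u)}(\langle\lambda,\alpha\rangle-c)\qquad(c\in\mathbb Q).$$
Put
$$\mathfrak t^*_+=\{\lambda:\operatorname{Im}\langle\lambda,\alpha\rangle>0\text{ for all }\alpha\in\Sigma(\mathfrak u)\},$$
and let $\Theta_Q$ be its open image in $\mathfrak t^*/W$.

**Lemma 1.1.** *Let $\lambda\in\mathfrak t^*_+$. Then $b(\lambda)\ne0$ for $b\in\mathcal B_Q$, and $\operatorname{Im}(w\lambda)(E)<\operatorname{Im}\lambda(E)$ for $w\notin W_L$.*

*Proof.* The first claim follows from $\lambda(E)=2\sum_{\alpha\in\Sigma(\mathfrak u)}\alpha(E)\langle\lambda,\alpha\rangle$. For the second, conjugate by $W_L$ to make $\operatorname{Im}\lambda$ dominant. Apply the letters of a reduced expression for $w$ in turn. Each subtracts a non-negative multiple of a simple root. The first one outside $W_L$ subtracts a positive multiple of a root in $\Sigma(\mathfrak u)$. ∎

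It follows that $\mathfrak t^*_+/W_L\simeq\Theta_Q$, so that $\Lambda=\lambda(E)$ is a continuous function on $\Theta_Q$. We extend it by zero to $\mathfrak t^*/W$. Fix an integer $m_0\ge r$. On $\Theta_Q$, the number $\Lambda$ is a simple root of $\tilde P(x)=\prod_{j=0}^{m_0}P(x-j)$. Define
$$p(x)=\frac{\tilde P(x)}{(x-\Lambda)\tilde P'(\Lambda)}=\sum_ip_ix^i.\tag{1.2}$$
The $p_i$ are continuous on $\Theta_Q$. For $\lambda\in\mathfrak t^*_+$ the value $p((w\lambda)(E))$ is $1$ if $w\in W_L$, and $0$ otherwise.

### 1.2. Unitary representations

Let $(\pi,\mathcal H)$ be a unitary representation on a separable Hilbert space. Let $\mathcal H^s$ be the Hilbert space of $C^s$-vectors, $\mathcal H^{-s}$ its antidual, and $\mathcal H^\infty=\bigcap_s\mathcal H^s$. A $G$-stable subspace of $\mathcal H^\infty$ that is dense in $\mathcal H$ is dense in $\mathcal H^\infty$ [22].

The infinitesimal character defines a spectral measure on $\mathfrak t^*/W$. Bounded Borel functions on this space therefore act on every $\mathcal H^s$, commuting with $G$. Bounded continuous functions act through central multipliers of $C^*(G)$. This follows from the Dauns–Hofmann theorem and the continuity of the infinitesimal character on $\widehat G$. We write $\mathcal H_Q$ for the spectral subspace of $\Theta_Q$.

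We use two standard facts about an irreducible unitary representation $\pi$.

**(F1)** If its infinitesimal character is not real, then $\pi$ is unitarily induced from a proper standard parabolic subgroup $LU$. The inducing representation has an infinitesimal character $\lambda\in\mathfrak t^*_+$ with $\operatorname{Im}\lambda$ orthogonal to the roots of $L$ [14, Thm. 16.10].

Consequently, if the infinitesimal character of $\pi$ lies in $\Theta_Q$, induction in stages gives $\pi\simeq\operatorname{Ind}_Q^G\tau\simeq\operatorname{Ind}_{\bar Q}^G\tau$. Here $\tau$ is irreducible and unitary, with infinitesimal character in $\mathfrak t^*_+$. In particular, $\Lambda$ is purely imaginary on unitary representations.

**(F2)** The space $\pi^\infty$ embeds in a minimal principal series $\operatorname{Ind}_{P_0}^G(\xi\otimes e^\nu)$, with $\nu\in\mathfrak a_{0,\mathbb C}^*$. The standard intertwining operator from $P_0$ to another minimal parabolic subgroup containing $\exp\mathfrak a_0$ is regular and bijective if $\langle\nu,\beta\rangle\notin\mathbb Q$ for every restricted root $\beta$ separating them. See [15] and [25, Chs. 3, 10, 11].

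## 2. The homogeneous spaces under consideration

### 2.1. The space $X$

Let $\mathbf H\subset\mathbf G$ be an $\mathbb R$-subgroup such that $\mathbf X=\mathbf G/\mathbf H$ is quasi-affine. Let $H$ be open in $G\cap\mathbf H(\mathbb R)$, and assume that $X=G/H$ has an invariant measure. These assumptions hold whenever $\mathbf H$ is reductive.

The space $X$ is a finite cover of a component of $\mathbf X(\mathbb R)$. For an $\mathbb R$-subvariety $\mathbf Z\subset\mathbf X$, we write $Z$ for the preimage of $\mathbf Z(\mathbb R)$ in $X$. Elements of $L^2(X)^{-s}$ are generalized functions of order at most $s$. If $X$ is symmetric, then $L^2(X)^\infty$ contains the Harish-Chandra Schwartz space.

### 2.2. Horospheres

Let $\mathbf X'\subset\mathbf X$ be an irreducible closed $\mathbf Q$-stable $\mathbb R$-subvariety. Since it is quasi-affine, its $\mathbf U$-orbits are closed and $\mathbb C(\mathbf X')^{\mathbf U}$ is the fraction field of $\mathbb C[\mathbf X']^{\mathbf U}$. Rosenlicht's theorem then gives a $\mathbf Q$-morphism $\operatorname{pr}$ from $\mathbf X'$ to an affine $\mathbf L$-variety with the following property. Over some smooth dense $\mathbf L$-stable open subset $\mathbf Y$, the map
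$$\operatorname{pr}:\mathbf Z=\operatorname{pr}^{-1}(\mathbf Y)\to\mathbf Y\tag{2.1}$$
is smooth and surjective, and its fibers are the $\mathbf U$-orbits. All of this is defined over $\mathbb R$.

Suppose that $\mathbf U$ acts generically freely on $\mathbf X$. Take $\mathbf X'=\mathbf X$, and put $X_Q=Z$ and $Y_Q=U\backslash X_Q$. Otherwise put $X_Q=Y_Q=\emptyset$. Let $\mathcal P$ be the set of proper standard $Q$ with $X_Q\ne\emptyset$.

For $f\in C_c^\infty(X)$, the Radon transform
$$R_Qf(Ux)=\int_Uf(ux)\,du$$
is a smooth function on $Y_Q$. We normalize the measure on $Y_Q$ by $\int_{Y_Q}R_Qf=\int_Xf$. Then
$$\sigma(l)h(y)=\delta(l)^{1/2}h(l^{-1}y)$$
is a unitary representation of $L$ on $L^2(Y_Q)$.

Let $L^2(Y_Q)^+$ be its spectral subspace for the infinitesimal characters $\lambda\in\mathfrak t^*_+$. Let $L^2(Y_Q)^{++}$ be the subspace where, in addition, $\operatorname{Im}\lambda$ is orthogonal to the roots of $L$.

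Write $L=MA$ for the Langlands decomposition. Let $A_Y$ be the kernel of the action of $A$ on $Y_Q$, and put $d_Q=\dim A/A_Y$. The group $A/A_Y$ acts freely and properly on an open set of full measure, as the action comes from an algebraic torus. Hence
$$\sigma|_A\ \text{is a multiple of}\ L^2(A/A_Y).\tag{2.2}$$

### 2.3. Transverse spaces

For $\xi\in\mathfrak g_{\mathbb C}$, let $\mathfrak u(\xi)$ be the sum of the generalized eigenspaces of $\operatorname{ad}\xi$ whose eigenvalues have positive real part.

**Definition 2.1.** The space $X$ is *transverse* if $\mathfrak u(\xi)\cap\mathfrak h_{\mathbb C}=0$ for a set of $\xi\in\mathfrak h_{\mathbb C}^\perp$ that is dense in the Euclidean topology.

**Lemma 2.2.** *The space $X$ is transverse in each of the following cases.*

*(i) $X$ is symmetric.*

*(ii) $\dim(\mathcal O\cap\mathfrak h_{\mathbb C})<\frac12\dim\mathcal O$ for every non-zero nilpotent orbit $\mathcal O\subset\mathfrak g_{\mathbb C}$ meeting $\mathfrak h_{\mathbb C}$.*

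*Proof.* In (i), the involution maps $\mathfrak u(\xi)$ to $\mathfrak u(-\xi)$, and these spaces meet trivially.

For (ii), let $\mathcal F$ be a conjugacy class of parabolic subalgebras $\mathfrak q\subset\mathfrak g_{\mathbb C}$. For $e\in\mathcal O$, the set of $\mathfrak q$ whose nilradical $\mathfrak u$ contains $e$ has dimension at most $\dim\mathcal F-\frac12\dim\mathcal O$ [7]. Hence the locus $\mathcal F_k$ where $\dim(\mathfrak u\cap\mathfrak h_{\mathbb C})=k\geq1$ satisfies $\dim\mathcal F_k+k<\dim\mathcal F$. On this locus,
$$\dim(\mathfrak q\cap\mathfrak h_{\mathbb C}^\perp)=\dim\mathfrak h_{\mathbb C}^\perp-\dim\mathcal F+k.$$
These subspaces therefore sweep out a set of positive codimension in $\mathfrak h_{\mathbb C}^\perp$. Finally, $\mathfrak u(\xi)$ is the nilradical of a parabolic subalgebra containing $\xi$. ∎

Condition (ii) passes to subgroups of $H$. It holds for $G_0^n/\operatorname{diag}G_0$ when $n\ge3$. It also holds for $(G_0\times G')/\operatorname{diag}G'$ whenever $G'\subset G_0$ is semisimple and contains no simple factor of $G_0$. Indeed, the orbit of a non-zero nilpotent element under $\mathbf G'$ cannot then be open in its orbit under $\mathbf G_0$.

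## 3. Main theorems

### 3.1. Convergence

For $b\in\mathcal Z(\mathfrak l)$, let $T_b$ be the distribution on $G$ obtained by convolving $b$ with Haar measure on $U$:
$$T_b(F)=\int_UF(bu)\,du\qquad(F\in C_c^\infty(G)).$$

**Theorem 3.1.** *There is a $b_0\in\mathcal B_Q$ such that $T_{b_0}$ is a finite sum of terms $u_1*\mu*u_2$, with $u_1,u_2\in\mathcal U(\mathfrak g)$ and $\mu$ a finite measure.*

The proof is given in Section 4. We call the multiples of $b_0$ in $\mathcal Z(\mathfrak l)$ *admissible*. They have the same property.

Let $b$ be admissible, and suppose that all two-sided derivatives of $F$ are bounded. Choose cutoff functions $\chi_n\in C_c^\infty(G)$ that eventually equal $1$ on each compact set and have uniformly bounded two-sided derivatives. Such functions are obtained by smoothing characteristic functions on both sides. By dominated convergence, $T_b(F)=\lim T_b(\chi_nF)$ exists and is independent of the cutoffs.

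For every unitary representation we can now define a bounded operator
$$I_b:\mathcal H^s\to(\mathcal H^{-s})^U,\qquad\langle I_bv,v'\rangle=T_b\big(\langle\pi(\cdot)v,v'\rangle\big),$$
where $s$ depends only on $b$. It commutes with bounded intertwining operators and respects direct integrals. Moreover,
$$I_{b'b}=b'I_b,\qquad\pi(l)I_b\pi(l)^{-1}=\delta(l)^{-1}I_b\quad(l\in L).\tag{3.1}$$

If the support of the matrix coefficient meets $U$ in a compact set, no regularization takes place. In particular,
$$I_bf=b(R_Qf)\ \text{ on }X_Q\qquad(f\in C_c^\infty(X)).$$
Thus $bR_Q$ has a unique continuous extension to $L^2(X)^\infty$, with values in the generalized functions on $Y_Q$. It is given by $\phi\mapsto(I_b\phi)|_{X_Q}$.

### 3.2. The Plancherel decomposition

From now on $\mathcal H=L^2(X)$. Let $L^2_{\rm ds}(X)$ be the closed span of its irreducible subrepresentations.

For $Q\in\mathcal P$, realize $\pi_\infty=\operatorname{Ind}_{\bar Q}^G\sigma$ on $L^2(U\times Y_Q)$. Choose a smooth section $\kappa:Y_Q\to X_Q$. The formula
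$$(J_t\Phi)\big(ua_{-t}\kappa(y)\big)=e^{-rt}\Phi(u,y)$$
defines a unitary operator $J_t:L^2(U\times Y_Q)\to\mathcal H$.

**Theorem 3.2.**

*(i) Almost every representation in $L^2(X)$ has an infinitesimal character with rational real part. The spectral subspace of the real infinitesimal characters is $L^2_{\rm ds}(X)$.*

*(ii) For $Q\in\mathcal P$, the strong limit*
$$\Omega_Q=\lim_{t\to\infty}e^{t\Lambda}J_t:\ \operatorname{Ind}_{\bar Q}^GL^2(Y_Q)^+\to\mathcal H_Q$$
*exists and is an isometric intertwining operator.*

*(iii) If $X$ is transverse, then each $\Omega_Q$ is surjective, and these operators give a unitary equivalence*
$$L^2(X)\simeq L^2_{\rm ds}(X)\oplus\bigoplus_{Q\in\mathcal P}\operatorname{Ind}_{\bar Q}^GL^2(Y_Q)^{++}.\tag{3.2}$$

*(iv) Let $L^2(Y_Q)=\int^\oplus L^2(Y_Q,\nu)\,d\nu$ be the decomposition under $A$. Then*
$$L^2(Y_Q)^{++}\simeq\bigoplus_\tau\int^\oplus(\tau\otimes e^{i\nu})\otimes\operatorname{Hom}_M\big(\tau,L^2(Y_Q,\nu)\big)\,d\nu.$$
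*Here $\tau$ runs over the countably many irreducible unitary representations of $M$ with rational infinitesimal character. The measure $d\nu$ is Lebesgue measure on the strictly $Q$-dominant part of $(\mathfrak a/\mathfrak a_Y)^*$.*

The proof is given in Section 6. The hypothesis in (iii) cannot be omitted. For $G=\mathrm{SL}(2,\mathbb R)$ and $X=\mathbb R^2\setminus\{0\}$, the principal series has multiplicity two on the left of (3.2) and one on the right.

### 3.3. Cusp forms

**Definition 3.3.** A function $\phi\in L^2(X)^\infty$ is a *cusp form* if for every proper standard $Q$ there is an admissible $b\in\mathcal B_Q$ such that $I_b\pi(g)\phi=0$ for all $g\in G$.

For transverse $X$, let $\mathcal H_{\le k}$ be the sum of $L^2_{\rm ds}(X)$ and the terms of (3.2) with $d_Q\le k$.

**Theorem 3.4.**

*(i) The space of cusp forms on $X$ is $L^2_{\rm ds}(X)^\infty$.*

*(ii) Let $X$ be transverse, $k\geq 0$, and $\phi\in L^2(X)^\infty$. Then $\phi\in\mathcal H_{\le k}$ if and only if for every $Q\in\mathcal P$ with $d_Q>k$ there is an admissible $b\in\mathcal B_Q$ such that*
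$$(bR_Q)(\pi(g)\phi)=0\qquad(g\in G).$$

*In both statements, $b$ can be chosen to depend only on $X$ and $Q$.*

The proof is given in Section 7. Where the discrete series contains functions that are non-cuspidal in the sense of [1] and [2], Definition 3.3 gives a larger space than those papers do. For the spaces of [3], the two notions agree on Schwartz functions.

## 4. Proof of Theorem 3.1

### 4.1. A splitting lemma

Let $\mathcal M=\mathcal U(\mathfrak g)/\mathcal U(\mathfrak g)\mathfrak u$. The algebra $\mathcal Z(\mathfrak l)$ acts on it by right multiplication.

**Lemma 4.1.** *Let $V$ be a finite-dimensional representation of $\mathbf G$. For some $b\in\mathcal B_Q$, the endomorphism $1\otimes b$ of the $\mathfrak g$-module $V\otimes\mathcal M$ factors through a finite sum of copies of $\mathcal M$.*

*Proof.* Let $V_j$ be the eigenspaces of $E$. The module $V\otimes\mathcal M$ has a filtration with quotients
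$$\mathcal M_j=\mathcal U(\mathfrak g)\otimes_{\mathcal U(\mathfrak q)}(V_j\otimes\mathcal U(\mathfrak l))\simeq\mathcal M^{\dim V_j}.$$
Let $\mathfrak i_j$ be the annihilator of $\mathcal M_j$ in $\mathcal Z(\mathfrak g)\otimes\mathcal Z(\mathfrak l)$. By Kostant's theorem [17], it contains $\prod_\mu(z-z(\lambda+\mu))$ for every $z\in\mathcal Z(\mathfrak g)$, where $\mu$ runs over the weights of $V_j$ with multiplicity. Its zeros therefore have the form $(\lambda+\mu,\lambda)$.

At a common zero of $\mathfrak i_i$ and $\mathfrak i_j$, with $i\ne j$, we have $w(\lambda+\mu')=\lambda+\mu$ and $\mu(E)\ne\mu'(E)$. Thus $w\notin W_L$. The solutions $\lambda$ form a rational translate of the fixed space of $w$. Now $w$ is a product of reflections in roots orthogonal to this space, and one of these roots lies in $\pm\Sigma(\mathfrak u)$. Hence some $d_c$ vanishes on all the solutions. By the Nullstellensatz, $\mathfrak i_i+\mathfrak i_j$ meets $\mathcal B_Q$.

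Consider a step $0\to\mathcal M'\to\mathcal M''\to\mathcal M_j\to0$ of the filtration. Taking products, we find $z+z'\in\mathcal B_Q$ with $z\mathcal M_j=0$ and $z'\mathcal M'=0$. Its action on $\mathcal M''$ factors through $\mathcal M'\oplus\mathcal M_j$. Induction finishes the proof. ∎

### 4.2. The integral

We may view $\mathcal M$ as the space of distributions on $G/U$ supported at the origin. The homomorphisms in Lemma 4.1 then transpose to $G$-equivariant differential operators
$$V^*\otimes C^\infty(G/U)\xrightarrow{S'}C^\infty(G/U)^n\xrightarrow{S}V^*\otimes C^\infty(G/U),$$
whose composite is right differentiation by $b$.

A function $F\in C_c^\infty(G)$ acts on $C^\infty(G/U)$ with the smooth kernel
$$K_F(g,g')=\int_UF(gug'^{-1})\,du.$$
On $V^*\otimes C^\infty(G/U)$, its kernel has entries $K_{\varphi F}$, where $\varphi$ runs over matrix coefficients of $V^*$. Compare the kernels of $SS'\circ F=S\circ F\circ S'$ at $(e,e)$. On the left we get $T_b(\varphi F)$. On the right we get a finite combination of derivatives of $K_F$. Therefore
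$$\varphi T_b\in\mathcal U(\mathfrak g)*T_1*\mathcal U(\mathfrak g).$$

Apply this to $\varphi(g)=\|g\|^{2N}$, using the Hilbert–Schmidt norm in a faithful algebraic representation. For large $N$, the function $\varphi^{-1}$ is integrable over $U$. All its two-sided derivatives are $O(\varphi^{-1})$. The Leibniz rule applied to $T_b=\varphi^{-1}(\varphi T_b)$ proves Theorem 3.1. ∎

## 5. Invariant generalized functions

In this section $E$ is any integral element. We write $e^{-tD}=e^{-rt}\pi(a_{-t})$.

### 5.1. Strata

Let $\mathbf Z$ be as in (2.1). For $z\in\mathbf Z$, let $\mathfrak u_z$ be the stabilizer in $\mathfrak u_{\mathbb C}$ and $N_z$ the normal space. Since $\mathbf Z$ is $\mathbf Q$-stable, $N_z^*\subset\mathfrak q_{\mathbb C}^\perp=\mathfrak u_{\mathbb C}$.

Let $\mathfrak u_{\ge j}$ be the sum of the eigenspaces of $\operatorname{ad}E$ with eigenvalue at least $j$. Shrink $\mathbf Z$ so that every term in
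$$n_Z=\sum_{j\ge1}\dim(N_z^*\cap\mathfrak u_{\ge j}),\qquad k_Z=\sum_{j\ge1}\dim(\mathfrak u_z\cap\mathfrak u_{\ge j})$$
is independent of $z$. We then call $\mathbf Z$ a *stratum*.

Let $\Xi_Z$ be the group of weights of $\mathbf B$-semi-invariant rational functions on $\mathbf Z$. The stratum is *regular* if some $\chi\in\Xi_Z$ has $\langle\chi,\alpha\rangle\ne0$ for all $\alpha\in\Sigma(\mathfrak u)$. It is *positive* if these numbers can all be chosen positive.

**Lemma 5.1.** *If $\mathbf Z$ is regular, then $\dim\mathfrak u_z\le\operatorname{codim}\mathbf Z$ and $k_Z\le n_Z$. If $X$ is transverse and $\mathbf Z$ is positive and not open, then $k_Z<n_Z$.*

*Proof.* At a generic $z$, extend the logarithmic differential of a semi-invariant to a covector $\xi\in T_z^*\mathbf X$. With the appropriate sign, $\xi\in\chi+[\mathfrak b,\mathfrak b]$. Thus $\operatorname{ad}\xi$ is invertible on $\mathfrak u_{\mathbb C}$ and preserves each $\mathfrak u_{\ge j}$.

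The restriction of $\xi$ to $T_z\mathbf Z$ is $\mathbf U_z$-invariant. Hence $[\mathfrak u_z,\xi]\subset N_z^*$. This gives the inequalities term by term. Moreover, $k_Z=n_Z$ implies $\dim\mathfrak u_z=\operatorname{codim}\mathbf Z$.

Suppose that this equality holds for a positive, non-open stratum. The vector bundle
$$\{(z,\xi):z\in\mathbf Z,\ \xi\in T_z^*\mathbf X\cap\mathfrak q_{\mathbb C}\}$$
then has dimension $2\dim\mathbf X-\dim\mathbf U$. Let $\mathcal E$ be its non-empty open subset where all eigenvalues of $\operatorname{ad}\xi$ on $\mathfrak u_{\mathbb C}$ have positive real part.

The map $\mathbf G\times_{\mathbf Q}\mathcal E\to T^*\mathbf X$ has discrete fibers, because $e\mathbf Q$ is an isolated zero of each such $\xi$ on $\mathbf G/\mathbf Q$. It is a holomorphic map between manifolds of equal dimension, so it is open. At every point $(x,\xi)$ of its image, $\mathfrak u(\xi)$ meets the stabilizer of $x$ non-trivially. This contradicts transversality. ∎

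**Lemma 5.2.** *Fix $s$. After shrinking $\mathbf Z$, there is an ideal $\mathfrak j_Z\subset\mathcal Z(\mathfrak l)$ with the following property. If a $U$-invariant generalized function $\eta$ of order at most $s$ is supported on $Z$ in a neighborhood of $Z$, then $\mathfrak j_Z\eta$ vanishes near $Z$.*

*If $\mathbf Z$ is not regular, then $\mathfrak j_Z$ contains a product of polynomials $d_c$. If $\mathbf Z$ is not positive, then $\mathfrak j_Z$ has no zeros in $\mathfrak t_+^*$.*

*Proof.* Suppose that $\eta$ has transversal order at most $i$. Its leading symbol is, locally, a $\mathfrak u$-invariant generalized section of $S^iN\otimes\det N$. It takes values in the subspaces killed by $\mathfrak u_z$. After shrinking $\mathbf Z$, these form a subbundle for each $i\le s$. This subbundle descends to an $\mathbf L$-equivariant bundle $\mathcal E_i$ on $\mathbf Y$, and the symbol is locally pulled back from $\mathcal E_i$.

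Let $\mathfrak j_i\subset\mathcal Z(\mathfrak l)$ annihilate the regular sections of $\mathcal E_i$. As $\mathbf Y$ is quasi-affine, these sections realize all finite jets. Thus $\mathfrak j_i$ acts by zero differential operators, and it lowers the transversal order of $\eta$. Put $\mathfrak j_Z=\mathfrak j_0\cdots\mathfrak j_s$.

Highest weight sections with weights in distinct cosets of $\Xi_Z$ are linearly independent over $\mathbb C(\mathbf Y)$. Indeed, in a minimal relation the ratios of the coefficients are semi-invariant. Only finitely many cosets therefore occur. The zeros of $\mathfrak j_Z$ lie in
$$W_L(F+\Xi_Z\otimes\mathbb C)$$
for a finite rational set $F$.

If $\mathbf Z$ is not regular, some root in $\Sigma(\mathfrak u)$ is orthogonal to $\Xi_Z$, and the Nullstellensatz gives the first assertion. Taking imaginary parts gives the second. ∎

### 5.2. A lower bound

**Proposition 5.3.** *Let $\eta$ be a $U$-invariant generalized function on $X$. Suppose that in a $Q$-stable neighborhood of $Z$ it is non-zero and supported on $Z$. Then there are $F_t\in C_c^\infty(X)$, an integer $\ell\ge0$ and a constant $c\ne0$ such that*
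$$\langle e^{-tD}\eta,F_t\rangle=e^{(\ell+(n_Z-k_Z)/2)t}(c+o(1))\qquad(t\to\infty).\tag{5.1}$$
*The $F_t$ are bounded and weakly convergent in every $\mathcal H^s$.*

*Proof.* Write $n=n_Z$, $k=k_Z$ and $\varepsilon=e^{-t}$. For a measure $\beta$ on $G$, let $\beta_t$ be its image under $g\mapsto a_tga_{-t}$. We work in a small neighborhood $O\subset Z$ of a point of $\operatorname{supp}\eta$.

*Part (a): rescaling.* The space $\mathfrak s_z=\{\xi\in\bar{\mathfrak u}:\xi z\in T_zZ\}$ is the annihilator of $N_z^*$. Its intersection with the sum of the eigenspaces of weights $-1,\dots,-j$ therefore has constant dimension.

Choose a smooth frame $\xi_i(z)$ of $\mathfrak s_z$ adapted to this filtration, and let $-l_i$ be the lowest weight in $\xi_i$. Complete the lowest components of the $\xi_i$ to a basis of $\bar{\mathfrak u}$ by fixed eigenvectors $e_i$, of weights $-j_i$. The $e_i$ span the normal space, and $\sum j_i=n$.

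Use the tubular coordinates $\exp(\sum x_ie_i)z$. For $\varphi\in C_c^\infty(O)$, let $m$ be the measure given by the generalized function $\varphi(z)\delta_0(x)$. Extend the $\xi_i$ smoothly off $Z$.

For small $y$, let $\gamma(\varepsilon,z,y)\in\bar U$ be the value at time $1$ of the solution of
$$\dot v\,v^{-1}=\sum_iy_i\,\varepsilon^{l_i}\operatorname{Ad}(a_{-t})\xi_i(a_tva_{-t}z),\qquad v(0)=e.$$
The right-hand side extends smoothly to $\varepsilon=0$. The curve $a_tva_{-t}z$ follows a vector field tangent to $Z$. Its endpoint $z'(\varepsilon,z,y)$ thus lies in $Z$, and $z'(0,z,y)=z$.

The map $(x,y)\mapsto v=\exp(\sum x_ie_i)\gamma(\varepsilon,z,y)$ is a chart near $e$, uniformly for small $\varepsilon\ge0$. In this chart,
$$m(a_tva_{-t}z)=\varepsilon^{-n}\varphi(z')\delta_0(x).$$
For $\beta\in C_c^\infty(\bar U)$ supported near $e$, integration in $v$ gives
$$e^{-nt}(\beta_t*m)|_Z\longrightarrow\varphi(z)\int_{\Gamma_z}\beta\,d\mu_z\quad\text{in }C_c^\infty(O).\tag{5.2}$$
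Here $\Gamma_z$ is the submanifold parametrized by $\gamma(0,z,y)^{-1}$, and $\mu_z$ is a positive measure depending smoothly on $z$. The $e_i$ are transversal to $\Gamma_z$ near $e$. Shifting $t$ shows that $(\beta_t*m)|_Z=O(e^{nt})$ for any $\beta\in C_c^\infty(\bar U)$.

*Part (b): an upper bound.* Choose a compact symmetric neighborhood $G_1$ of $e$ with $G_1^2\subset\bar UUL$. We claim that for $\beta\in C_c^\infty(G)$ supported in $G_1$,
$$\|\beta_t*m\|_\infty=O(e^{(n+k-2r)t}).\tag{5.3}$$

The function is supported in $a_tG_1a_{-t}\operatorname{supp}m$. After translation by an element of $a_tG_1a_{-t}$, it suffices to estimate it on $\operatorname{supp}m$, with $\beta$ replaced by a fixed majorant $\beta^{\bar U}*\beta^U*\beta^L$. The three factors are non-negative test functions on the indicated groups. The measure $\beta^L*|m|$ has compact support and bounded density with respect to a smooth $U$-invariant measure on $Z$.

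Let $C_0\subset Z$ be compact. The action map from $U\times Z$ onto the orbit relation is a submersion, and that relation is closed by (2.1). Hence there is a compact $C\subset U$ such that $z,u^{-1}z\in C_0$ implies $u\in U_zC$. On compact subsets of $Z$, the density of $\beta_t^U*\beta^L*|m|$ is therefore bounded by a constant times
$$e^{-2rt}\operatorname{vol}_U(U_zC\cap a_tC'a_{-t})\ \le\ \mathrm{const}\cdot e^{-2rt}\operatorname{vol}_{U_z}(U_z\cap a_tC''a_{-t}),$$
with fixed compact sets $C',C''\subset U$. For this inequality, cover the set on the left by $U_z$-translates of a fixed compact set, and use that $a_{-t}Ca_t$ is bounded.

The space $\mathfrak u_z$ projects isomorphically onto a coordinate subspace of an eigenbasis whose weights have sum $k$. The last volume is thus $O(e^{kt})$, locally uniformly in $z$.

Finally, convolution with $\beta_t^{\bar U}$, evaluated on $\operatorname{supp}m$, involves only a small neighborhood of $\operatorname{supp}m$. By part (a) it contributes a factor $O(e^{nt})$. This proves (5.3).

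*Part (c): the pairing.* Choose $\beta^L$ so close to the Dirac measure that $\eta'=\pi(\beta^L)^*\eta$ is non-zero near $O$. There is a unique finite expansion
$$\langle\eta',F\rangle=\sum_I\langle\psi_I,(e^IF)|_Z\rangle$$
near $O$, where the $e^I$ are ordered monomials in the $e_i$. Put $|I|=\sum I_ij_i$, and let $\ell$ be the largest value of $|I|$ with $\psi_I\ne0$.

Since $e^I(\beta_t^{\bar U}*m)=e^{|I|t}(e^I\beta^{\bar U})_t*m$, equation (5.2) gives
$$e^{-(n+\ell)t}\langle\eta',\beta_t^{\bar U}*m\rangle\longrightarrow\sum_{|I|=\ell}\Big\langle\psi_I,\ \varphi\int_{\Gamma_z}e^I\beta^{\bar U}\,d\mu_z\Big\rangle.$$
As a functional of $\beta^{\bar U}\otimes\varphi$, the limit is a distribution in transversal normal form along $\{(v,z):v\in\Gamma_z\}$. One of its coefficients is non-zero. We can therefore choose $\beta^{\bar U}$ and $\varphi$ so that the limit is some $c\ne0$.

Take $\beta=\beta^U*\beta^L*\beta^{\bar U}$, supported in $G_1$, with $\int\beta^U=1$. Put
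$$F_t=e^{(r-(n+k)/2)t}\,\beta*(a_{-t}m).$$
The $U$-invariance of $\eta$ now gives (5.1).

*Part (d): convergence.* The functions $\beta*(a_{-t}m)=a_{-t}(\beta_t*m)$ have bounded $L^1$-norm and satisfy (5.3). The same holds with $\beta$ replaced by any derivative. Hence $F_t$ is bounded in every $\mathcal H^s$, and it remains to prove convergence as a distribution.

If $n+k>2r$, then $\|F_t\|_1\to0$. If $n+k<2r$, then $\|F_t\|_\infty\to0$. If $n+k=2r$, observe that each curve $a_{-t}z$ either converges in $X$ or leaves every compact set, since its image in $\mathbf X$ is algebraic in $e^{-t}$. Dominated convergence then applies to the pairing with any test function. ∎

### 5.3. Vanishing

**Proposition 5.4.** *For each $s$ there are a product $b_1$ of polynomials $d_c$ and an ideal $\mathfrak j\subset\mathcal Z(\mathfrak l)$ without zeros in $\mathfrak t_+^*$ such that the following holds for $\eta\in(\mathcal H^{-s})^U$.*

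*(i) If $\|e^{-tD}\eta\|_{-s}\to0$, or if $D\eta=i\nu\eta$ with $\nu\in\mathbb R\setminus\{0\}$, then $b_1\eta=0$.*

*(ii) If $X$ is transverse, $\|e^{-tD}\eta\|_{-s}$ is bounded for $t\ge0$, and $\eta$ vanishes on $X_Q$, then $\mathfrak j\eta=0$.*

*Proof.* We prove the assertions for $\eta$ supported in a closed $\mathbf Q$-stable $\mathbb R$-subvariety $\mathbf X'$. We use Noetherian induction on $\mathbf X'$, for all $s$ simultaneously. The hypotheses are preserved by $\mathcal Z(\mathfrak l)$, with a larger $s$.

We may assume that the image of $X'$ is Zariski dense in $\mathbf X'$. Choose a stratum $\mathbf Z$, open in $\mathbf X'$, to which Lemma 5.2 applies.

*Ad (i).* If $\mathbf Z$ is regular, then $n_Z\ge k_Z$. Equation (5.1) is then incompatible with $\|e^{-tD}\eta\|_{-s}\to0$. It is also incompatible with $D\eta=i\nu\eta$, because its left-hand side would be $e^{-i\nu t}$ times a convergent function. Thus $\eta$ vanishes near $Z$.

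If $\mathbf Z$ is not regular, Lemma 5.2 gives a fixed product of polynomials $d_c$ that makes $\eta$ vanish near $Z$. In both cases, apply the induction hypothesis to $\mathbf X'\setminus\mathbf Z$.

*Ad (ii).* If $\mathbf Z$ is positive and not open, then $n_Z>k_Z$, and (5.1) shows that $\eta$ vanishes near $Z$. If $\mathbf Z$ is positive and open, then $\mathfrak u_z=0$ by Lemma 5.1. We may then assume $Z\subset X_Q$, where $\eta$ vanishes by hypothesis.

If $\mathbf Z$ is not positive, apply a finite set of generators of $\mathfrak j_Z$ to $\eta$ and use the induction hypothesis. The product of the two ideals has no zeros in $\mathfrak t_+^*$. ∎

## 6. Proof of Theorem 3.2

### 6.1. The discrete series

Write $\mathcal H=\int^\oplus\pi_x\,dx$ with $\pi_x$ irreducible. Fix $s$ and an integral $E\in\mathfrak a_0$. By (1.1), the eigenvalues of $D$ on $(\pi_x^{-s})^U$ are roots of $P$. A Borel enumeration of these roots gives measurable fields of eigenspaces.

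A square-integrable section $\eta$ of one of these fields, supported where the eigenvalue has positive real part, satisfies $\|e^{-tD}\eta\|_{-s}\to0$. Proposition 5.4(i) applies to it. There are only countably many pairs $(s,E)$, so for almost every $x$ we conclude:

$(*)$ *For every integral $E\in\mathfrak a_0$, each $U$-invariant distribution vector of $\pi_x$ that is a $D$-eigenvector with eigenvalue of positive real part is killed by a product of polynomials $d_c$.*

Embed such a $\pi_x$ as in (F2). The infinitesimal character of $\xi$ is rational. Suppose that $\operatorname{Re}\nu$ is not rational, and write
$$\operatorname{Re}\nu=\nu_0+c_1\nu_1+\dots+c_m\nu_m.$$
Here the $\nu_i$ are rational, $\nu_1\ne0$, and $1,c_1,\dots,c_m$ are linearly independent over $\mathbb Q$.

Let $L$ be the centralizer of $\nu_1,\dots,\nu_m$. Every root outside $L$ has irrational inner product with $\operatorname{Re}\nu$. Also $\langle\operatorname{Re}\nu,\nu_1\rangle\neq0$. We can thus choose an integral $E$ with centralizer $L$ and $\operatorname{Re}\nu(E)<0$.

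By (F2) we may replace $P_0$ by $(P_0\cap L)U$. Evaluation at $e$ then gives a non-zero $U$-invariant distribution vector with $D$-eigenvalue $-\overline{\nu(E)}$. We can take it to be a $\mathcal Z(\mathfrak l)$-eigenvector, with parameter $-\bar\nu$ plus a rational weight. No $d_c$ vanishes at this parameter, contradicting $(*)$. This proves the first assertion of (i).

Only finitely many irreducible representations have a given infinitesimal character. The real part of the spectrum is therefore carried by a countable set, and hence is discrete.

Conversely, suppose that an irreducible subrepresentation of $\mathcal H$ has non-real infinitesimal character. Write it as $\operatorname{Ind}_Q^G\tau$ by (F1). Evaluation at $e$ gives a non-zero $U$-invariant $\eta$ on which $\mathcal Z(\mathfrak l)$ acts by some $\lambda\in\mathfrak t_+^*$. Its $D$-eigenvalue is non-zero and purely imaginary. Proposition 5.4(i) gives $b_1(\lambda)=0$, contradicting Lemma 1.1. This proves (i).

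### 6.2. Existence of the wave operators

Fix $Q\in\mathcal P$, and write $Y=Y_Q$ and $R=R_Q$.

**Lemma 6.1.** *For $g\in G$, the operators $J_t^{-1}\pi(g)J_t$ converge strongly to $\pi_\infty(g)$. The corresponding statement holds for bounded continuous functions of the infinitesimal character.*

*Proof.* For almost every $u\in U$ we can write $gu=u'l\bar u$. Then
$$gua_{-t}\kappa(y)=u'a_{-t}\,l(a_t\bar ua_{-t})\kappa(y).$$
For large $t$ we have $l(a_t\bar ua_{-t})\kappa(y)=u_t\kappa(y_t)$, where $u_t$ is bounded and $y_t\to ly$. In the coordinates defining $J_t$, the element $g$ thus sends $(u,y)$ to $(u'a_{-t}u_ta_t,y_t)$, which tends to $(u',ly)$.

The limit is the action on $G\times_{\bar Q}Y$ that defines $\pi_\infty$. All these maps preserve $du\,dy$, so almost everywhere convergence gives strong convergence. This passes to $C^*(G)$ and then to its multipliers. ∎

For $\omega\in C_c^\infty(U)$, put
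$$V_t^\omega=e^{rt}\pi(\omega)\pi(a_{-t}).$$
For $f\in C_c^\infty(X_Q)$, a substitution gives
$$(J_t^{-1}V_t^\omega f)(u,y)=\int_U\omega(ua_{-t}u'^{-1}a_t)f(u'\kappa(y))\,du'.$$
Consequently,
$$V_t^\omega f=J_t(\omega\otimes Rf)+o(1)\quad\text{in }\mathcal H.\tag{6.1}$$

These vectors are bounded in every $\mathcal H^s$ for $t\ge0$. To see this, move an element of $\mathfrak g$ through $\pi(\omega)$. Its $\mathfrak u$-components become derivatives of test functions on $U$. Its $\bar{\mathfrak q}$-components pass through $\pi(a_{-t})$ with bounded coefficients. Each derivative of $V_t^\omega f$ is thus a combination, with bounded coefficients, of vectors of the same form.

Put $D'=E-r$. Then $\frac d{dt}V_t^\omega=-V_t^\omega D'$ and $RD'=DR$. If $w\in\mathcal U(\mathfrak u)$ is a monomial of weight $j$, then
$$V_t^\omega w=e^{-jt}V_t^{\omega*w},\qquad P(D'-j)w=wP(D').$$
By (1.1) and induction, $\tilde P(D')$ belongs to the right ideal generated by monomials of weight greater than $m_0$. Since $\|V_t^\omega\|=O(e^{rt})$, we find for $\chi\in C_c(\Theta_Q)$ that
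$$\frac d{dt}\,e^{t\Lambda}V_t^\omega p(D')\chi f=-e^{t\Lambda}V_t^\omega(D'-\Lambda)p(D')\chi f=O(e^{-t}).$$
Thus $e^{t\Lambda}V_t^\omega p(D')\chi f$ converges.

This vector equals $e^{t\Lambda}\sum_i(\chi p_i)V_t^\omega D'^if$. On $L^2(Y)$, the operator $D$ is multiplication by $\lambda(E)$. By the property stated after (1.2), the operator $\sum_i\chi p_iD^i$ is therefore $\chi$ times the projection $h\mapsto h^+$ onto $L^2(Y)^+$. Lemma 6.1 and (6.1) now give
$$e^{t\Lambda}V_t^\omega p(D')\chi f=e^{t\Lambda}J_t\big(\omega\otimes\chi(Rf)^+\big)+o(1).\tag{6.2}$$

The vectors $\omega\otimes\chi(Rf)^+$ span a dense subspace of $\operatorname{Ind}_{\bar Q}^GL^2(Y)^+$. Hence $\Omega_Q$ exists and is isometric. Its range lies in $\mathcal H_Q$ by (6.2), and it is equivariant by Lemma 6.1. This proves (ii).

### 6.3. Completeness

**Lemma 6.2.** *Let $Q$ be proper and standard, $b\in\mathcal B_Q$ admissible, and $\mathcal N\subset\mathcal H$ closed and invariant. Consider the generalized functions*
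$$\eta=p(D)I_b\chi v\qquad(v\in\mathcal N^\infty,\ \chi\in C_c(\Theta_Q)).$$
*Suppose that they all vanish, or that $X$ is transverse and they all vanish on $X_Q$. Then $\mathcal N\perp\mathcal H_Q$.*

*Proof.* By (1.1), $(D-\Lambda)\eta=0$. Hence $e^{-tD}\eta=e^{-t\Lambda}\eta$ is bounded in a fixed $\mathcal H^{-s}$. By the hypothesis and Proposition 5.4(ii), all these $\eta$ are killed by an ideal $\mathfrak j$ without zeros in $\mathfrak t_+^*$.

It follows that $\mathfrak j\,p(D)I_b=0$ on almost every irreducible constituent of $\mathcal N\cap\mathcal H_Q$. By (F1), such a constituent is $\operatorname{Ind}_{\bar Q}^G\tau$, where $\tau$ has infinitesimal character $\lambda\in\mathfrak t_+^*$.

Take $v=\omega\otimes w$, with $\omega\in C_c^\infty(U)$, $\int\omega=1$ and $0\neq w\in\tau^\infty$. The support of its diagonal matrix coefficient meets $U$ in a compact set. For $j\in\mathfrak j$, the defining integral therefore gives
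$$0=\langle jp(D)I_bv,v\rangle=j(\lambda)b(\lambda)\|w\|^2.$$
This contradicts Lemma 1.1 and the choice of $\mathfrak j$. Thus $\mathcal N\cap\mathcal H_Q=0$, and the spectral projection onto $\mathcal H_Q$ kills $\mathcal N$. ∎

Assume now that $X$ is transverse. If $Q\notin\mathcal P$, then $X_Q=\emptyset$ and Lemma 6.2 gives $\mathcal H_Q=0$.

Let $Q\in\mathcal P$, and take $\omega$ real with $\int\omega=1$. Every $U$-invariant distribution vector $\eta$ satisfies
$$\langle\eta,v\rangle=\langle e^{-tD}\eta,V_t^\omega v\rangle\qquad(v\in\mathcal H^\infty).\tag{6.3}$$
Suppose in addition that $(D-\Lambda)\eta=0$, and that $\chi\eta=\eta$ for a real $\chi\in C_c(\Theta_Q)$. Since $D'^*=-D$ and $\Lambda^*=-\Lambda$, we have
$$\langle\eta,f\rangle=\langle\eta,p(D')\chi f\rangle=\langle\eta,e^{t\Lambda}V_t^\omega p(D')\chi f\rangle.$$
For $f\in C_c^\infty(X_Q)$, the vectors on the right are bounded in every $\mathcal H^s$. We may therefore pass to the limit in (6.2):
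$$\langle\eta,f\rangle=\big\langle\eta,\Omega_Q(\omega\otimes\chi(Rf)^+)\big\rangle.\tag{6.4}$$

Let $\mathcal N$ be the orthogonal complement of the range of $\Omega_Q$ in $\mathcal H_Q$. By (6.4), the generalized functions in Lemma 6.2 vanish on $X_Q$. Hence $\mathcal N=0$, and $\Omega_Q$ is surjective.

By (F1), every non-real unitary infinitesimal character is represented, for some standard $Q$, by a $\lambda\in\mathfrak t_+^*$ with $\operatorname{Im}\lambda$ orthogonal to the roots of $L$. This $Q$ is unique, since it is determined by the dominant conjugate of $\operatorname{Im}\lambda$. Restricting the $\Omega_Q$ to these spectral subspaces and using (i) proves (3.2).

Finally, for any $X$, the constituents of $L^2(Y_Q)^{++}$ have the form $\tau\otimes e^{i\nu}$, with $\nu$ strictly dominant and the infinitesimal character of $\tau$ real. By (i) and (ii), that character is almost everywhere rational. Only countably many $\tau$ occur, and (2.2) gives (iv). ∎

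## 7. Proof of Theorem 3.4

Let $\mathcal N$ be the closed invariant subspace generated by $\phi$. The translates of $\phi$ span a dense subspace of $\mathcal N^\infty$. Each vanishing condition in the theorem is therefore equivalent to the same condition on all of $\mathcal N^\infty$.

### 7.1. Consequences of vanishing

Note that $p(D)I_b\chi v=\sum_iD^iI_b(\chi p_i)v$. If $\phi$ is a cusp form, Lemma 6.2 thus gives $\mathcal N\perp\mathcal H_Q$ for every proper standard $Q$. By (F1) and Theorem 3.2(i), $\mathcal N\subset L^2_{\rm ds}(X)$.

Likewise, the vanishing condition in (ii) gives $\mathcal N\perp\mathcal H_Q$ whenever $d_Q>k$. Hence $\mathcal N\subset\mathcal H_{\le k}$.

### 7.2. The choice of $b$

Fix $Q$. Write $I=I_{b_0}:\mathcal H^s\to\mathcal H^{-s}$ and $n=\deg P$. The adjoint $I^*$ also maps $\mathcal H^s$ to $(\mathcal H^{-s})^U$. By (3.1),
$$\langle zIv,v'\rangle=\langle v,z^\dagger I^*v'\rangle\qquad(z\in\mathcal Z(\mathfrak l)),\tag{7.1}$$
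where $\dagger$ is the formal adjoint for the normalized action $\delta^{1/2}\pi$ of $L$. We have $D^\dagger=-D$. Since complex conjugation permutes $\Sigma(\mathfrak u)$, we also have $d_c^\dagger=\pm d_{-c}$.

Take $b_1$ from Proposition 5.4 for the order $s+2n$. With the appropriate sign,
$$b=\pm D^nb_1b_1^\dagger b_0$$
is an admissible element of $\mathcal B_Q$. It depends only on $X$ and $Q$.

Partition $\mathfrak t^*/W$ into countably many bounded Borel sets with the following properties. On each set, the distinct roots $\Lambda_j$ of $P$ are Borel functions with constant multiplicities and uniformly separated values. Each $\operatorname{Re}\Lambda_j$ is either identically zero, or of constant sign and bounded away from zero.

By continuity of $I_b$, it suffices to treat smooth vectors $v$ with spectrum in one such set. Partial fractions give polynomials $q_j$ of degree less than $n$, with bounded Borel coefficients, such that
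$$Iv=\sum_j\eta_j,\qquad\eta_j=q_j(D)Iv,\qquad(D-\Lambda_j)^n\eta_j=0.$$

If $\operatorname{Re}\Lambda_j>0$, then $e^{-tD}\eta_j\to0$ in $\mathcal H^{-s-2n}$. Hence $b_1\eta_j=0$.

If $\operatorname{Re}\Lambda_j<0$, let $v'$ be a smooth vector with spectrum in the same set, and put $\eta'=\bar q_j(-D)I^*v'$. By (7.1), $(D+\bar\Lambda_j)^n\eta'=0$. Hence $b_1\eta'=0$, and (7.1) gives $b_1^\dagger\eta_j=0$.

Thus only the terms with $\operatorname{Re}\Lambda_j=0$ can contribute to $I_bv$.

### 7.3. The remaining terms

If $v\in L^2_{\rm ds}(X)^\infty$, its spectrum is real by Theorem 3.2(i). The remaining terms then have $\Lambda_j=0$ and are killed by $D^n$. Hence $I_bv=0$, which proves (i).

Now let $X$ be transverse, $v\in\mathcal H_{\le k}^\infty$ and $d_Q>k$. Almost everywhere on $\mathcal H_{\le k}$, the vector $\operatorname{Im}\lambda$ lies in a rational subspace of dimension at most $k$. By (2.2), this happens almost nowhere on $\pi_\infty=\operatorname{Ind}_{\bar Q}^GL^2(Y_Q)$. The two representations are therefore disjoint.

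Let $\Pi$ be the projection onto the chosen spectral piece of $\mathcal H_{\le k}$, and suppose that $\operatorname{Re}\Lambda_j=0$. By Lemma 6.1, every weak limit point of the contractions $e^{t\Lambda_j}\Pi J_t$ intertwines $\pi_\infty$ with $\mathcal H_{\le k}$. These contractions thus tend weakly to zero.

For $f\in C_c^\infty(X_Q)$, equation (6.3) gives
$$\langle e^{t(D-\Lambda_j)}\eta_j,f\rangle=\langle\eta_j,e^{t\Lambda_j}\Pi V_t^\omega f\rangle.$$
The right-hand side tends to zero, by (6.1) and the Sobolev bounds following it. The left-hand side is a polynomial in $t$, so it vanishes identically. At $t=0$ this says that $\eta_j$ vanishes on $X_Q$. Hence $(bR_Q)v=0$, which proves (ii). ∎
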